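# Gaussian elimination, Sard's theorem and the spectral invariants of Hamiltonian diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Oh's theorem on the existence and the axioms of spectral invariants on a closed symplectic manifold. One round of Gaussian elimination in the Floer complex produces a cycle realizing the mini-max value. Combined with the quantitative Sard theorem, the same elimination proves the spectrality axiom for every smooth Hamiltonian, with no assumption of nondegeneracy or rationality.

**Contents**

§1. Introduction and the main results
§2. The action spectrum and its sheets
§3. The filtered Floer complex
§4. Construction of the invariants
§5. Verification of the axioms
§6. Remarks on transversality

## §1. Introduction and the main results

Let $(M,\omega)$ be a closed connected symplectic manifold. Hofer [Ho] measured the size of a Hamiltonian by
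$$\|H\|=\int_0^1(\max H_t-\min H_t)\,dt .$$
Minimizing over the Hamiltonians that generate $\widetilde\phi\in\widetilde{Ham}(M,\omega)$ gives a conjugation invariant pseudo-norm $\|\widetilde\phi\|$. Spectral invariants are homologically selected critical values of the action functional that vary continuously in this norm. They go back to Viterbo [V], and to Schwarz [Sc] for aspherical manifolds. The theorem for arbitrary $(M,\omega)$ was stated by Oh [Oh1, Theorem I].

Its difficult part is *spectrality*, the assertion that the mini-max value is a critical value. When the periods of $\omega$ are dense, so are the critical values, and they need not form a closed set. The published version [Oh2] of Oh's construction claims spectrality only for discrete periods. For nondegenerate Hamiltonians it was proved in [Oh3] by Cerf theory, assuming strong semi-positivity. Usher [U1] proved it for nondegenerate Hamiltonians on any $M$, by a best approximation theorem over Novikov rings; see also [FOOO]. For degenerate Hamiltonians with dense periods, [Oh1, §6.1] asserts without proof the needed compactness of the capping discs. We know of no proof of this case, and recent work such as [Go] still excludes it.

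To state the theorem, put
$$\Gamma=\pi_2(M)/(\ker\omega\cap\ker c_1),\qquad G=\omega(\Gamma)\subset\mathbb R .$$
A *capped loop* $p=[z,w]$ is a loop $z$ with a bounding disc $w$, taken modulo spheres that vanish in $\Gamma$. Its action is
$$\mathcal A_H(p)=-\int w^*\omega-\int_0^1H_t(z(t))\,dt .$$
Gluing in $A\in\Gamma$ gives $p\#A$ and lowers the action by $\omega(A)$. The set of critical values of $\mathcal A_H$ is $\operatorname{Spec}(H)$.

The Novikov ring $\Lambda$ consists of the rational series $\sum c_Aq^A$ having, for each $\lambda$, only finitely many terms with $\omega(A)\le\lambda$. For $a=\sum a_Aq^A$ in $QH^*(M)=H^*(M;\mathbb Q)\otimes\Lambda$, set
$$v(a)=\max\{-\omega(A)\mid a_A\ne0\}.$$

**Theorem I.** *For each $0\neq a\in QH^*(M)$ there is a continuous function $\rho(\,\cdot\,;a)$ on the normalized continuous functions on $[0,1]\times M$. Its value on a smooth Hamiltonian depends only on the element of $\widetilde{Ham}(M,\omega)$ generated, and the following hold.*

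1. **(Spectrality)** $\rho(\widetilde\phi;a)\in\operatorname{Spec}(\widetilde\phi)$ *for every* $\widetilde\phi$.
2. **(Projective invariance)** $\rho(\widetilde\phi;ca)=\rho(\widetilde\phi;a)$ *for* $0\ne c\in\mathbb Q$.
3. **(Normalization)** $\rho(\mathrm{id};a)=v(a)$.
4. **(Symplectic invariance)** $\rho(\eta\widetilde\phi\eta^{-1};\eta_*a)=\rho(\widetilde\phi;a)$ *for every symplectomorphism* $\eta$.
5. **(Triangle inequality)** $\rho(\widetilde\phi\widetilde\psi;a\cdot b)\le\rho(\widetilde\phi;a)+\rho(\widetilde\psi;b)$ *when* $a\cdot b\neq0$.
6. **($C^0$-continuity)** $|\rho(\widetilde\phi;a)-\rho(\widetilde\psi;a)|\le\|\widetilde\phi\widetilde\psi^{-1}\|$.
7. **(Monodromy shift)** *If $h$ is a based Hamiltonian loop and $\widetilde h$ lifts its action to capped loops, then*
$$\rho(h\cdot\widetilde\phi;\widetilde h_*a)=\rho(\widetilde\phi;a)+I_\omega([h,\widetilde h]).$$

In (7), $\widetilde h_*$ is Seidel's action and $I_\omega$ is the constant by which $\widetilde h$ shifts the action; see §5.4.

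Three points in the wording of [Oh1] need interpretation.

- We take $v(a)$ to be the level of the leading term, as in its Lemma 5.4.
- Its axiom (4) omits $\eta_*$. This is correct when $\eta_*a=a$, but fails for a quarter turn of $T^2$.
- As in [Oh2], Hamiltonian paths are smooth. A function that is merely $C^1$ need not have a flow.

The proof has three ingredients. The first is Gaussian elimination (§4.2), which replaces the approximation theorem of [U1] by a few lines. With the routine arguments of §§5.2–5.4, it gives all previously known cases of Theorem I. Neither Cerf theory nor $K$-area is needed.

The other two ingredients serve only the remaining case. In §2 we show that the action has a single-valued branch near the periodic orbits, so that nearby capped loops lie on well-defined *sheets*. In §3 we show that changing sheets costs a proportional amount of energy. It follows in §5.1 that elimination visits only finitely many sheets above a given level, uniformly over nondegenerate approximations of $H$.

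We quote only the basic constructions of Floer theory, listed in §3, and Yomdin's form of Sard's theorem.

Several ideas are borrowed. The definition of $\rho$ and the proofs of (2)–(7) follow [Sc], [Oh2], [En], with the slit surface of [AS]. The elimination is the non-Archimedean one behind the singular value decomposition of Usher and Zhang [UZ]. Step 2 of §5.1 is a form of the stability of barcodes and of boundary depth [UZ], [U2]. The closest precedent for Proposition 2.3 is the theorem of Feng and Xiong [FX] that an infinite orbit of finitely many circle rotations has positive box dimension. The analogue of its conclusion for closed one-forms occurs as a hypothesis in [FS, Theorem 12]. Bounds on homology classes by energy are familiar in nondegenerate Novikov theory; compare [BH], [On].

**Convention.** We use $\omega(X_H,\cdot)=dH$ and $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$. Every $H_t$ has mean value zero. We write $H\sim K$ if $H$ and $K$ are joined by a smooth family with constant time-one map. We fix an identification $G\cong\mathbb Z^r$ and write $|g|_G$ for the $\ell^1$-norm, while $|g|$ is the absolute value of the real number $g$.

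## §2. The action spectrum and its sheets

The first lemma is due to Oh [Oh4]. It makes $\operatorname{Spec}(\widetilde\phi)$ well defined.

**Lemma 2.1.** *If $H\sim K$, then $\operatorname{Spec}(H)=\operatorname{Spec}(K)$.*

*Proof.* Let $H^s$ be the connecting family. The $s$-derivative of its time-one map is generated by the function
$$x\mapsto\int_0^1\partial_sH^s_t(\phi^t_{H^s}x)\,dt .$$
This function is therefore constant, and it has mean zero, so it vanishes. Cap the orbits of a fixed point $x$ continuously in $s$. They are critical points, so the $s$-derivative of their action is minus the displayed integral, which is zero. ∎

For the rest of this section $H$ is smooth and one-periodic. Let $\operatorname{Per}(H)$ be the compact set of its contractible one-periodic orbits.

Call a compact subset of $\mathbb R$ *thin* if, for every $\kappa>0$, it can be covered by $O(\epsilon^{-\kappa})$ intervals of length $\epsilon$ as $\epsilon\to0$. Yomdin's theorem [Y] says that the critical values of a $C^k$ function on a closed $m$-ball can be covered by $O(\epsilon^{-m/k})$ such intervals. Thus the critical values of a smooth function on a closed ball form a thin set.

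**Lemma 2.2.** *$\operatorname{Per}(H)$ is a finite union of compact sets $Z_i$, each carrying a continuous family of cappings $p_i(z)$, such that the function $S_i(z)=\mathcal A_H(p_i(z))$ has thin image. In particular $\operatorname{Spec}(H)$ has measure zero.*

*Proof.* Take a chart around the initial point of an orbit, and a cut-off $\chi(t)$ equal to $0$ near $t=0$ and to $1$ near $t=1$. For $x$ in a small closed ball, form the loop
$$z_x(t)=\phi_H^t\big(x+\chi(t)((\phi_H^1)^{-1}x-x)\big)$$
and cap these loops continuously. Their action is a smooth function of $x$. If $x$ is a fixed point, then $z_x$ is its orbit, so $x$ is a critical point of this function. Apply Yomdin's theorem, and cover $\operatorname{Per}(H)$ using finitely many balls. Finally, $\operatorname{Spec}(H)=\bigcup_iS_i(Z_i)+G$. ∎

For small $\delta$, call two capped loops *$\delta$-close* if the loops are at $C^0$-distance less than $\delta$ and the cappings differ by the cylinder of short geodesics between them.

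**Proposition 2.3.** *There exist $\delta>0$ and a $G$-valued function $\sigma$, defined on the capped loops $\delta$-close to a critical point of $\mathcal A_H$, such that*
$$\sigma(p\#A)=\sigma(p)-\omega(A),\qquad \sigma(p)=\sigma(p')\ \text{ whenever $p,p'$ are $\delta$-close.}$$

We call $\sigma(p)$ the *sheet* of $p$. Note that $\mathcal A_H(p)-\sigma(p)$ depends only on the underlying loop.

*Proof.* On $Z_i\cap Z_j$ the difference $S_j-S_i$ is a locally constant function with values in $G$. So all these differences take values in one finite set.

Given $\epsilon>0$, cut each $S_i(Z_i)$ at all its gaps of length greater than $\epsilon$. Call the preimages in $Z_i$ of the resulting parts *pieces*. They are compact. By thinness there is $N=N(\epsilon)$, of size $O(\epsilon^{-\kappa})$ for every $\kappa>0$, such that there are at most $N$ pieces and $S_i$ oscillates by at most $2N\epsilon$ on each.

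Form a graph whose vertices are the pieces. For each value of $S_j-S_i$ on $P\cap P'$, where $P\subset Z_i$ and $P'\subset Z_j$, draw an edge from $P$ to $P'$ labelled by that value. The *period* of a closed walk is the sum of its labels. Let $G_\epsilon\subset G$ be the group generated by the periods.

This group is generated by the periods $g$ of closed walks without repeated vertices. Such a period satisfies
$$|g|_G\le CN,\qquad |g|\le 2N^2\epsilon, \tag{2.1}$$
with $C$ independent of $\epsilon$. The first bound holds because the labels lie in a fixed finite set. For the second, regroup the sum by vertices: each vertex contributes a difference of two values of $S_i$ on one piece.

As $\epsilon$ decreases, the pieces are subdivided, so $G_\epsilon$ can only shrink. Hence its rational span is a fixed subspace $V\subset\mathbb R$ for all small $\epsilon$.

Suppose $d=\dim_{\mathbb Q}V>0$, and fix a basis $e_1,\dots,e_d$ of the group $V\cap G$. For each small $\epsilon$ choose $d$ independent periods $g_l=\sum_k m_{lk}e_k$ satisfying (2.1). The integers $m_{lk}$ are $O(N)$, and their determinant is a nonzero integer. Cramer's rule gives
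$$|e_1|=O(N^{d+1}\epsilon)\longrightarrow0,$$
which is absurd. So $G_\epsilon=0$ for some $\epsilon$.

For this $\epsilon$ we can choose $g_P\in G$ so that every edge from $P$ to $P'$ has label $g_P-g_{P'}$. The functions $S_i+g_P$ then agree on overlaps and define a continuous function $S$ on $\operatorname{Per}(H)$. On critical points put $\sigma=\mathcal A_H-S$.

This function is $G$-valued and transforms as required under $\Gamma$. It is locally constant over each of the finitely many closed pieces, hence locally constant. By compactness, there is $\delta>0$ such that $\sigma$ agrees on any two $3\delta$-close critical points. Extend $\sigma$ by giving a capped loop the value of any $\delta$-close critical point. ∎

## §3. The filtered Floer complex

For nondegenerate $H$, the graded $\Lambda$-module $CF_*(H)$ consists of the rational series in the critical points of $\mathcal A_H$ with finitely many terms above each action level. The *level* $\lambda(\alpha)$ is the largest action occurring in $\alpha$, and $\lambda(0)=-\infty$.

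Fix a compatible almost complex structure $J$. The Floer equation is
$$\partial_\tau u+J\big(\partial_tu-X_{H^\tau}(u)\big)=0. \tag{3.1}$$
We use the following standard constructions [HS], [PSS], [Se], [FOn], [LT], [FOOO].

**(F1)** There are a differential $\partial$ and continuation chain maps $h_{HK}:CF_*(H)\to CF_*(K)$, defined by monotone linear interpolation. One has $1-h_{KH}h_{HK}=\partial T+T\partial$, where $T$ is defined by interpolations that move from $H$ towards $K$ and then return.

**(F2)** The PSS chain maps between the Morse complex over $\Lambda$ and $CF_*(H)$ induce an isomorphism $\Phi_H:QH^*(M)\to HF_*(H)$ and its inverse. These respect the gradings, commute with continuation, and carry the quantum product to the pants product.

**(F3)** All these operators are $\Lambda$-linear. A matrix coefficient of any of them vanishes unless the defining equation has a stable solution, possibly broken and with sphere bubbles, with the given capped asymptotics.

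**(F4)** Symplectomorphisms and lifted Hamiltonian loops transport the auxiliary data. They induce isomorphisms of Floer complexes that commute with continuation in homology.

Differentiating the action along a solution of (3.1) from $p_-$ to $p_+$ gives
$$0\le E(u):=\iint|\partial_\tau u|^2=\mathcal A_{H^{-\infty}}(p_-)-\mathcal A_{H^{+\infty}}(p_+)-\iint(\partial_\tau H^\tau)(u). \tag{3.2}$$
The identity persists for stable solutions if the areas of the bubbles are included in $E(u)$. Consequently:

- $\partial$ does not raise levels;
- $h_{HK}$ and $T$ raise levels by at most $\|H-K\|$;
- the PSS maps, which interpolate between $0$ and $H$, raise levels by at most $\|H\|$. Here the level on the Morse complex is $v$.

**Lemma 3.1.** *Let $H$ be any smooth one-periodic Hamiltonian, with $\sigma$ as in Proposition 2.3. There are a convex $C^1$-neighborhood $\mathcal N$ of $H$ and constants $L,C_0>0$ with the following properties.*

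*(a) For $K\in\mathcal N$, the function $\sigma$ is defined at the critical points of $\mathcal A_K$, and $|\mathcal A_K-\sigma|\le L$ there.*

*(b) Every stable solution of (3.1) with all $H^\tau\in\mathcal N$ and with nondegenerate ends satisfies*
$$|\sigma(p_+)-\sigma(p_-)|_G\le C_0E(u).$$

*Proof.* Let $\mathcal K$ be the set of contractible loops with $\|\dot z-X_H(z)\|_{L^2}\le2\theta$. It is bounded in $W^{1,2}$. By Arzelà–Ascoli we can fix $\theta>0$ so small that $\mathcal K$ lies within $C^0$-distance $\delta$ of $\operatorname{Per}(H)$. Take $\mathcal N$ bounded and so small that $|X_K-X_H|\le\theta$ for $K\in\mathcal N$.

A critical point of $\mathcal A_K$ is then joined to one of $\mathcal A_H$ by a short geodesic cylinder of bounded area. Since $S$ is bounded, (a) follows.

For (b), choose a closed $\mathbb R^r$-valued two-form $\zeta$ whose integral over each sphere $A$ is the vector $-\omega(A)\in G=\mathbb Z^r$. Put $I([z,w])=\int w^*\zeta$. Then $Q=I-\sigma$ is independent of the capping, so it is a function on $\mathcal K$.

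We claim that $Q$ is Lipschitz for the $L^2$-distance. If $z,z'\in\mathcal K$ are at $C^0$-distance less than $\delta$, integrating $\zeta$ over the geodesic cylinder gives
$$|Q(z)-Q(z')|\le C\,d_{L^2}(z,z')\,(\|\dot z\|_{L^2}+\|\dot z'\|_{L^2}).$$
As $\mathcal K$ is totally bounded in $C^0$, this also shows that $Q$ is bounded. For the remaining pairs, equicontinuity bounds $d_{L^2}(z,z')$ from below. This proves the claim. Extend each component of $Q$ to a Lipschitz function on all loops, by the formula $\inf_{z'\in\mathcal K}\big(Q(z')+C\,d_{L^2}(z,z')\big)$.

Let $u$ be a cylinder component, with the loops $u(\tau)$ capped continuously. Put
$$e(\tau)=\|\partial_\tau u(\tau)\|_{L^2},\qquad f(\tau)=I(u(\tau))-Q(u(\tau)).$$
The function $f$ is locally Lipschitz. By (3.1) we have $\|\partial_tu\|_{L^2}\le e+C$, so $|f'|\le Ce(1+e)$ almost everywhere.

On the open set $\{e<\theta\}$ the loop $u(\tau)$ lies in $\mathcal K$. There $f=\sigma(u(\tau))$ is continuous with values in $\mathbb Z^r$, so $f'=0$. Off this set, $e(1+e)\le(1+\theta^{-1})e^2$. Thus $|f'|\le C_0e^2$ almost everywhere, and integration proves (b) for $u$.

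A sphere bubble changes the sheet by its $\zeta$-integral, which is at most a constant times its area. Summing over the components finishes the proof. ∎

## §4. Construction of the invariants

### 4.1. Definition and finiteness

For nondegenerate $H$ define
$$\rho(H;a)=\inf\{\lambda(\alpha)\mid[\alpha]=\Phi_H(a)\}.$$
The Morse differential does not involve $q$, so the least level of a Morse cycle representing $a$ is $v(a)$. The estimates after (3.2) therefore give
$$|\rho(H;a)-v(a)|\le\|H\|,\qquad|\rho(H;a)-\rho(K;a)|\le\|H-K\|. \tag{4.1}$$
In particular $\rho$ is finite and independent of the auxiliary data.

Nondegenerate one-periodic Hamiltonians are $\|\cdot\|$-dense among the normalized continuous functions on $[0,1]\times M$. So $\rho$ extends uniquely to these functions with (4.1) intact. This proves continuity and axiom (3). Axiom (2) is immediate from the definition.

If $a_k$ are the nonzero homogeneous components of $a$, then
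$$\rho(H;a)=\max_k\rho(H;a_k). \tag{4.2}$$
Indeed, by (4.1) only finitely many $\rho(H;a_k)$ lie above any given number, locally uniformly in $H$. So the maximum exists, and it suffices to treat nondegenerate $H$. The components of a cycle representing $a$ represent the $a_k$, which gives "$\ge$". Only finitely many of these components have level above the right-hand side. Replacing them by nearly optimal cycles gives "$\le$".

### 4.2. Gaussian elimination

Fix a nondegenerate $H$ and a degree $k$. Since $\omega$ is injective on $\Gamma_0=\ker c_1\subset\Gamma$, the series supported on $\Gamma_0$ form a field $\Lambda_0$. The space $CF_k(H)$ is finite dimensional over $\Lambda_0$. A basis is obtained by choosing one generator from each $\Gamma_0$-orbit.

We define maps $\Pi_m$ of $CF_k(H)$, starting from $\Pi_0=1$. Put
$$D_m=\Pi_m\partial:CF_{k+1}(H)\to CF_k(H).$$
An *arrow* $y\to x$ of $D_m$ is a pair of generators such that $x$ occurs in $D_my$. Its *drop* is $\mathcal A_H(y)-\mathcal A_H(x)$.

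If $D_m\ne0$, choose an arrow $y_m\to x_m$ of least drop $\beta_m$, called the *pivot*. One exists because there are finitely many $y$ up to translation. Let $\pi_m$ be the projection along $b_m=D_my_m$ onto the coordinate hyperplane omitting $x_m$. Set $\Pi_{m+1}=\pi_m\Pi_m$.

**Lemma 4.1.** *The rank of $D_m$ falls by one at each step, so the process ends with a map $\Pi$ satisfying $\Pi\partial=0$. Moreover:*

*(a) For each cycle $\alpha$, the cycle $\Pi\alpha$ has the least level in the class of $\alpha$.*

*(b) If $D_m\neq0$ and $b=\partial c$ lies in the image of $D_m$, then $\lambda(b)\le\lambda(c)-\beta_m$.*

*(c) There is $B(H)$ such that each boundary $b$ of degree $k$ has a primitive of level at most $\lambda(b)+B(H)$.*

*Proof.* The generator $x_m$ is a term of highest action in $b_m$, so $\pi_m$ does not raise levels. Its kernel is spanned by $b_m\in\operatorname{im}D_m$, which gives the statement on ranks. By induction, $\Pi_m$ is a projection onto a coordinate subspace, does not raise levels, and changes each chain by a boundary.

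If $\alpha'$ is homologous to $\alpha$, then $\Pi\alpha=\Pi\alpha'$ has level at most $\lambda(\alpha')$. This is (a). For (b), note that $b=\Pi_mb=D_mc$. For (c), write $b=\sum_m(\Pi_mb-\Pi_{m+1}b)$. The $m$-th summand is a multiple of $b_m$ of level at most $\lambda(b)$, so it suffices to fix a primitive of each $b_m$. ∎

Part (a), together with (4.2), is spectrality for nondegenerate $H$. When $G$ is discrete, the degenerate case follows at once by Arzelà–Ascoli.

## §5. Verification of the axioms

### 5.1. Proof of spectrality

Let $H$ be any smooth one-periodic Hamiltonian. By (4.2) we may assume that $a$ is homogeneous, of Floer degree $k$. Take $\sigma,\mathcal N,L,C_0$ from Lemma 3.1 and put
$$C=2C_0,\qquad\hbar=1/C .$$
Choose nondegenerate $H_j\in\mathcal N$ converging smoothly to $H$, with $\|H_j-H_1\|\le\hbar$. Fix a cycle $\alpha_1$ representing $\Phi_{H_1}(a)$, and put $\alpha_j=h_{H_1H_j}\alpha_1$. We run the elimination in $CF_k(H_j)$ and keep track of the sheets.

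Call a subset of $G$ *admissible* if it has only finitely many elements above each real number. Finite unions and sums of admissible sets are admissible. So is the additive monoid generated by an admissible set of negative numbers. We shall prove:

$(*)$ *There is an admissible set, independent of $j$, containing the sheets of all generators occurring in $\Pi\alpha_j$.*

The *shift* of an arrow $y\to x$ is $g=\sigma(x)-\sigma(y)$. By Lemma 3.1(a), its drop $E$ satisfies $|E+g|\le2L$.

Write $b_m=c(x_m-R)$, where $c\in\mathbb Q$ and $x_m$ does not occur in $R$. Then $\pi_m$ is computed by replacing every translate of $x_m$ by the same translate of $R$, and repeating indefinitely. This is the geometric series for the inverse of the $x_m$-coordinate of $b_m$.

Let $g_*$ be the shift of the pivot. A single *replacement*, passing from one generator to another, lowers the action by $E-\beta_m\ge0$ and changes the sheet by $g-g_*$. Here $E$ and $g$ are the drop and shift of an arrow out of $y_m$. If a further replacement follows, then this one led to a lower translate of $x_m$, so $g-g_*<0$.

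**Step 1: pivots with $\beta_m\le\hbar$.** By (F3), (3.2) and Lemma 3.1(b), each arrow of $D_0$ has $|g|_G\le C_0E$. For $g\ne0$ we have $|g|_G\le2|g|_G-1$. Hence
$$|g|_G\le C\max(E-\hbar,0). \tag{5.1}$$

Suppose (5.1) holds for the arrows of $D_m$, and $\beta_m\le\hbar$. Then $g_*=0$. The function
$$\varphi(s)=C\max(s+\beta_m-\hbar,0)$$
is convex and vanishes at $0$, so it is superadditive on $[0,\infty)$. Also $\varphi(s)\le Cs$.

An arrow of $D_m$ with drop $\beta_m+s$ has shift of norm at most $\varphi(s)$. A replacement lowering the action by $s$ changes the sheet by at most $\varphi(s)$ in norm. Every arrow of $D_{m+1}$ arises from an arrow of $D_m$ followed by replacements. By superadditivity, (5.1) holds for $D_{m+1}$.

Let $m_j$ be the first index at which $D_m=0$ or $\beta_m>\hbar$. We have shown that (5.1) holds for $D_{m_j}$, however large $m_j$ may be.

Each generator $x$ of $\Pi_{m_j}\alpha_j$ arises from a generator $p$ of $\alpha_1$ by a continuation solution followed by replacements. Lemma 3.1(b), (3.2) and $\varphi(s)\le Cs$ give
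$$|\sigma(x)-\sigma(p)|_G\le C\big(\mathcal A_{H_1}(p)-\mathcal A_{H_j}(x)+\hbar\big).$$
Thus these differences, and the shifts of $D_{m_j}$, lie in the admissible set
$$\{g\in G\mid\ |g|_G\le C(2L+\hbar-g)\}.$$
The sheets occurring in the fixed chain $\alpha_1$ form an admissible set, by Lemma 3.1(a). So one admissible set $W$, independent of $j$, contains the shifts of $D_{m_j}$ and the sheets of $\Pi_{m_j}\alpha_j$.

**Step 2: the remaining pivots are bounded in number and in drop.** Let $f=h_{H_jH_1}$ and $f'=h_{H_1H_j}$. By (F1), every boundary $b\in CF_k(H_j)$ satisfies
$$b=f'fb+\partial Tb, \tag{5.2}$$
and each of $f,f',T$ raises levels by at most $\hbar$.

Suppose $D_{m_j}\neq0$, and let $b$ be in its image with $fb=0$. Then $b=\partial Tb$, and Lemma 4.1(b) gives $\lambda(b)\le\lambda(b)+\hbar-\beta_{m_j}$. This forces $b=0$. So $f$ is injective on the image of $D_{m_j}$, and at most
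$$N_1=\dim_{\Lambda_0}CF_k(H_1)$$
steps of the elimination remain.

Next, for any boundary $b$, choose a primitive $c$ of $fb$ as in Lemma 4.1(c). By (5.2), $f'c+Tb$ is a primitive of $b$. Its level is at most $\lambda(b)+B$, where $B=\max(B(H_1),0)+2\hbar$. Lemma 4.1(b), applied to $b=b_m$, shows that $\beta_m\le B$ for all $m$ and $j$.

**Step 3: the remaining pivots preserve admissibility.** Suppose an admissible set $W$ contains the shifts of $D_m$ and the sheets of $\Pi_m\alpha_j$. By Step 2, $g_*$ lies in the finite set
$$F=\{g\in W\mid g\ge-B-2L\}.$$
Put $U=\{0\}\cup(W-F)$, and let $U^-$ be the monoid generated by the negative elements of $U$. Any sequence of replacements changes the sheet by an element of $U+U^-$.

Hence $W+U+U^-$ contains the shifts of $D_{m+1}$ and the sheets of $\Pi_{m+1}\alpha_j$. This set is admissible, contains $W$, and depends only on $W$, $B$ and $L$. Applying this enlargement $N_1$ times proves $(*)$.

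**Step 4: passage to the limit.** Let $p_j=[z_j,w_j]$ be a term of highest action in $\Pi\alpha_j$. By Lemma 4.1(a) and (4.1),
$$\mathcal A_{H_j}(p_j)=\rho(H_j;a)\longrightarrow\rho(H;a).$$
So $\sigma(p_j)$ is bounded below, and by $(*)$ it takes only finitely many values. Pass to a subsequence along which $\sigma(p_j)=g$ is constant and $z_j$ converges in $C^1$ to some $z\in\operatorname{Per}(H)$.

Let $p_j'$ be the capping of $z$ close to $p_j$. Then $\sigma(p'_j)=g$, so $\mathcal A_H(p_j')=S(z)+g$ for all large $j$. Since $\mathcal A_{H_j}(p_j)-\mathcal A_H(p_j')\to0$, we obtain
$$\rho(H;a)=S(z)+g\in\operatorname{Spec}(H).\qquad∎$$

### 5.2. Proof of homotopy invariance and continuity

Let $\chi$ be a smooth nondecreasing map of $[0,1]$ onto itself, constant near both ends. For smooth $H$ put $H^\chi_t=\chi'(t)H_{\chi(t)}$. Then $H^\chi$ is one-periodic, $H^\chi\sim H$, and $\chi$ can be chosen to make $\|H^\chi-H\|$ arbitrarily small.

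Suppose $H^s$ realizes $H\sim K$. By §5.1 and Lemma 2.1, the continuous function $s\mapsto\rho((H^s)^\chi;a)$ takes values in $\operatorname{Spec}(H)$. This set has measure zero by Lemma 2.2, so the function is constant. Letting $\chi$ tend to the identity gives $\rho(H;a)=\rho(K;a)$.

Thus $\rho$ descends to $\widetilde{Ham}(M,\omega)$. Every element of this group has a one-periodic generator, so §5.1 proves (1).

If $K$ generates $\widetilde\psi$ and $F$ generates $\widetilde\psi^{-1}\widetilde\phi$, then $K\#F$ generates $\widetilde\phi$, and $\|K\#F-K\|=\|F\|$. Now (6) follows from (4.1) and the conjugation invariance of the pseudo-norm. ∎

### 5.3. Proof of the triangle inequality

Represent $\widetilde\phi$ and $\widetilde\psi$ by $H$ and $K$ vanishing near $t=0\in S^1$. Let $F$ be the Hamiltonian that runs $K$ and then $H$, each at double speed. It generates $\widetilde\phi\widetilde\psi$. By (4.1) we may perturb $H$ and $K$ so that all three are nondegenerate.

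Slit two copies of $\mathbb R\times S^1$ along $[0,\infty)\times\{0\}$ and glue them crosswise. The result is a pair of pants, with two incoming ends and one outgoing end of circumference two. Impose (3.1) with $H$ on one copy and with $K$ on the other. Both vanish near the slits, so the equation is smooth. After rescaling, it is the equation for $F$ on the outgoing end.

Nothing depends on $\tau$, so the computation (3.2) gives, for each stable solution with inputs $p,p'$ and output $p''$,
$$0\le E(u)=\mathcal A_H(p)+\mathcal A_K(p')-\mathcal A_F(p'').$$
By (F3), the pants product therefore satisfies $\lambda(\alpha*\alpha')\le\lambda(\alpha)+\lambda(\alpha')$. If $\alpha$ and $\alpha'$ represent $a$ and $b$, then $\alpha*\alpha'$ represents $a\cdot b$ by (F2). Taking infima proves (5). ∎

### 5.4. Proof of symplectic invariance and the monodromy shift

By (4.1) it suffices to treat nondegenerate $H$. A symplectomorphism $\eta$ gives an isomorphism $CF_*(H)\to CF_*(H\circ\eta^{-1})$ that preserves actions. It also transports the PSS data, so it induces $\eta_*$ on $QH^*(M)$. This proves (4).

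Let the one-periodic Hamiltonian $F$ generate the loop $h$. From the formula for $F\#H$,
$$\mathcal A_{F\#H}\circ\widetilde h-\mathcal A_H=\mathcal A_F\circ\widetilde h-\mathcal A_0 .$$
The right side has zero differential, because $h_t$ is symplectic and $\frac{d}{dt}(h_tz)-X_F(h_tz)=dh_t(\dot z)$. Its constant value is $I_\omega([h,\widetilde h])$. Evaluating on a constant loop and using the proof of Lemma 2.1 shows that it depends only on the homotopy class of $(h,\widetilde h)$.

So the isomorphism $\widetilde h:CF_*(H)\to CF_*(F\#H)$ of (F4) shifts all levels by $I_\omega([h,\widetilde h])$. Seidel's action [Se] is characterized by $\Phi_{F\#H}(\widetilde h_*a)=\widetilde h\,\Phi_H(a)$. This proves (7) and completes the proof of Theorem I. ∎

## §6. Remarks on transversality

On a strongly semi-positive manifold, (F1)–(F4) are obtained by perturbing $J$. The perturbations may depend on $j$ and on the point of the domain, and may be taken arbitrarily $C^0$-small. The proof of Lemma 3.1 uses $J$ only through the comparison of $|\partial_\tau u|$ with $|\partial_tu-X_{H^\tau}|$ and through the area of holomorphic spheres. Its constants are therefore uniform under such perturbations.

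On a general closed manifold the operators are defined by virtual counts, and (F3) says that an empty compactified moduli space contributes zero. Our estimates hold for all stable solutions, regular or not, so they apply unchanged. The argument also works verbatim over any other ground field for which (F1)–(F4) are available, such as the one used in the de Rham model of [FOOO].
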